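\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{\bf Irreducible symplectic orbifolds of dimension four with second Betti number at least 15}
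\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a four-dimensional irreducible symplectic orbifold with $b_2\geq15$ is either a manifold of $K3^{[2]}$-type or an orbifold of Nikulin-type. The bound is optimal. In particular, the Nikulin deformation class is characterized by $b_2=16$, and the value $b_2=15$ does not occur.
\end{abstract}

\section{Introduction}
\subsection{Motivations and main results}

An \emph{irreducible symplectic orbifold} is a compact K\"ahler space with quotient singularities in codimension at least $4$, whose smooth locus is simply connected and has its holomorphic $2$-forms spanned by a symplectic form. Much of the theory of hyperk\"ahler manifolds is available for these spaces, including the global Torelli theorem and the description of the K\"ahler cone by wall divisors \cite{Men20,MR20}. These tools apply inside a given deformation class. The basic problem they leave open is to find the deformation classes.

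For smooth fourfolds, Guan \cite{Gua01} proved that $b_2\leq8$ or $b_2=23$. Debarre, Huybrechts, Macr\`i and Voisin \cite{DHMV} characterized the $K3^{[2]}$-type by its cohomology ring. After the proof of the SYZ conjecture (see \cite{EM26}), Fu, Wang and Zheng \cite{FWZ} showed that $b_2=23$ suffices. A classification of smooth hyperk\"ahler manifolds with $b_2\geq5$ has since been announced (see \cite{EMq} and the note in \cite[Section 1]{FWZ}).

Singular fourfolds are much more numerous: dozens of deformation classes are known \cite{Fuj83,Men22,BGMM}. Fu and Menet \cite{FM21} proved that $b_2\leq23$ still holds, but the known singular examples all have $b_2\leq16$. The value $16$ is attained by the following one.

\begin{defi}
Let $\iota$ be a symplectic involution of a manifold $Y$ of $K3^{[2]}$-type. Blowing up the singular surface of $Y/\iota$ gives a \emph{Nikulin orbifold}. Its deformations are the orbifolds of \emph{Nikulin-type}.
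\end{defi}

This class contains the Prym fibrations of Markushevich and Tikhomirov \cite{MT07}. Its lattice was computed in \cite{Men15}, and its wall divisors by Menet and Rie\ss\ in \cite{MR22}. We show that it is the only singular class in its range.

\begin{thm}\label{main}
Let $X$ be an irreducible symplectic orbifold of dimension $4$ with $b_2(X)\geq15$. Then one of the following holds:
\begin{itemize}
\item[(i)] $b_2(X)=23$ and $X$ is a manifold of $K3^{[2]}$-type;
\item[(ii)] $b_2(X)=16$ and $X$ is of Nikulin-type.
\end{itemize}
\end{thm}

Nothing is assumed about the local groups, the number of singular points, the lattice or the Fujiki constant. The bound cannot be lowered, since one of Fujiki's orbifolds has $b_2=14$ \cite{Fuj83,Men22}. As an application, the list of wall divisors in \cite{MR22} is valid for every singular irreducible symplectic orbifold of dimension $4$ with $b_2\geq15$ (Corollary \ref{walls}).

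\begin{rmk}
The proof uses the recent generalised abundance theorem, from the preprint \cite{OAI}. It is stated as Theorem \ref{abundance} and is used only to obtain a Lagrangian fibration from a nef isotropic class.
\end{rmk}

Unlike in the smooth case, the base of a Lagrangian fibration can be singular, as happens already for Nikulin orbifolds. An important step is therefore to find a good fibration.

\begin{prop}[Compare Propositions \ref{factorial}, \ref{plane} and \ref{nomultiple}]
An orbifold as in Theorem \ref{main} has a projective deformation with a Lagrangian fibration over $\bP^2$ whose fibers are reduced outside a finite set.
\end{prop}

\subsection{Organization of the paper and sketch of the proof}

Section \ref{reminders} collects the facts we need on Riemann--Roch and on Lagrangian fibrations. In Section \ref{base}, we read the singularities of the base from the local terms of the Riemann--Roch formula of $X$. A finite Fourier transform then yields an isotropic class whose base is factorial. In Section \ref{modular}, paramodular cusp forms bound the discriminant and show that the base is $\bP^2$. In Section \ref{radon}, we show that the Radon transform of the local system of the fibration has finite monodromy, and that it comes from a K3 surface of degree $2$ or $4$. This determines the fibers up to isogeny. Section \ref{lattices} determines the isogeny. Section \ref{end} produces a rational section on a small deformation and concludes the proof. Section \ref{application} gives the application.

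Several ideas come from the smooth case. Restricting to a line and bounding the number of singular fibers with the Igusa form $\chi_{10}$ is the method of \cite{FWZ}, which builds on work of Thier and Sawon. Our Lemma \ref{big} adapts \cite[Lemma 3.1]{FWZ}. Recovering a surface over the dual plane goes back to Markushevich \cite{Mar96}, and projective duality is also the starting point of \cite{EMq}. The two quartic surfaces and the involution used at the end appear in \cite{MT07,Men14}.

\subsection{Notation and convention}
\begin{itemize}
\item Throughout, $X$ is an irreducible symplectic orbifold of dimension $4$ with $b:=b_2(X)\geq15$. Its symplectic form is $\sigma$ and its Beauville--Bogomolov form is $q$.
\item The topological Euler characteristic is denoted by $e$.
\item For a local system $V$ on a dense open subset $j:C^\circ\hookrightarrow C$ of a smooth projective curve, $H^1(C,V)$ means $H^1(C,j_*V)$.
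\item A lattice in a four-dimensional symplectic $\Q$-vector space has \emph{type $(1,d)$} if the primitive integral multiple of the form has elementary divisors $(1,d)$.
\end{itemize}

\section{Reminders on symplectic orbifolds and their fibrations}\label{reminders}
\subsection{Riemann--Roch and Betti numbers}

The singular points of $X$ are isolated, of the form $\C^4/G_x$ with $G_x\subset\Sp_4(\C)$ acting freely away from $0$. Set $\Lambda:=H^2(X_{\reg},\Z)$, a torsion-free group. Each $\lambda\in\Lambda$ is the class of a topological orbifold line bundle, on which $G_x$ acts by a character $\lambda_x$. All these characters are trivial exactly when $\lambda$ lies in the finite index subgroup $\Lambda_0:=H^2(X,\Z)$. We define
\begin{equation}\label{defw}
w(\lambda):=\sum_{x}\ \sum_{g\in G_x\smallsetminus\{1\}}\frac{1-\lambda_x(g)}{|G_x|\det(1-g)} .
\end{equation}
This is a function on $\Lambda/\Lambda_0$, preserved by parallel transport. Since $0<\det(1-g)\leq16$, grouping $g$ with $g^{-1}$ shows that $w(\lambda)\geq0$, with equality only for $\lambda\in\Lambda_0$.

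\begin{lemma}\label{RR}
If $q(\lambda)=0$, then $3-w(\lambda)$ is an integer. It equals $\chi(X,\cO_X(\lambda))$ when $\lambda$ is the class of a Weil divisor.
\end{lemma}
\begin{proof}
By the Fujiki relations \cite{Men20,FM21}, $\int\lambda^4=\int c_2\lambda^2=0$. Kawasaki's index theorem \cite{Kaw81} then shows that the Dolbeault operator twisted by $\lambda$ has index $\chi(\cO_X)-w(\lambda)$. Finally $\chi(\cO_X)=3$.
\end{proof}

\begin{lemma}\label{b3}
We have $b_3(X)=0$.
\end{lemma}
\begin{proof}
By \cite[Section 3]{FM21}, $b_3+b_4\leq46+10b$ and $b_4\geq b(b+1)/2$. Hence $b_3\leq(23-b)(b+4)/2\leq76$. The Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}(b+2)$ acts on $H^3\oplus H^5$ with half-integral weights \cite{Tig}. As $b+2\geq17$, the Weyl orbit of such a weight has at least $256$ elements. Since $2b_3<256$, this representation is zero.
\end{proof}

\subsection{Lagrangian fibrations}

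\begin{thm}[\cite{OAI}]\label{abundance}
Let $(Y,\Delta)$ be a complex projective klt $\Q$-pair with $K_Y+\Delta$ pseudo-effective, and let $N$ be a nef $\Q$-Cartier divisor. If $K_Y+\Delta+N$ is nef, then it is numerically equivalent to a semiample $\Q$-divisor.
\end{thm}

\begin{defi}
Let $\eta\in\Lambda$ be isotropic and non-zero. A \emph{very general fibration of class $\eta$} is a Lagrangian fibration $f:X\to B$ on a deformation of $X$, still denoted by $X$, such that:
\begin{itemize}
\item[(i)] ample classes of $B$ pull back to multiples of $\eta$;
\item[(ii)] the period is very general among those orthogonal to some non-degenerate lattice of rank $2$ containing $\eta$.
\end{itemize}
\end{defi}

Such an $X$ is projective of Picard number $2$ \cite{Men20}. Its transcendental Hodge structure $T\subset H^2(X,\Q)$ is irreducible of dimension $b-2\geq13$, and is very general in a period domain of dimension $b-4\geq11$.

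\begin{lemma}
For every $\eta$ there is a very general fibration of class $\eta$.
\end{lemma}
\begin{proof}
We may take $\eta$ primitive in $\Lambda_0$. By Meyer's theorem, it extends to a basis $\eta,h_0$ of a primitive totally isotropic sublattice of $\Lambda_0$. Choose $h_1\in\Lambda_0$ with $q(\eta,h_1)\neq0$ and a prime $p$. All squares in the saturation of $\langle\eta,h_0+ph_1\rangle$ are divisible by $p$. The squares of primitive wall divisors are bounded \cite[Section 7]{LMP}, so for large $p$ this lattice contains none.

By surjectivity of the period map \cite{Men20}, it is the Picard lattice of a deformation satisfying (ii). There the K\"ahler cone is the positive cone \cite[Corollary 4.14]{MR20}. So $\pm\eta$ is nef, and Theorem \ref{abundance} gives the fibration.
\end{proof}

From now on $f:X\to B$ is a very general fibration. By \cite{Schw}, $B$ is a klt del Pezzo surface of Picard number $1$, all fibers are Lagrangian of pure dimension $2$, and the general fiber $F$ is an abelian surface. The smooth locus of $B$ is simply connected, because $X_{\reg}$ is. The restriction $H^2(X,\Q)\to H^2(F,\Q)$ kills $T$ and $\eta$, so it has rank $1$.

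A divisor of $X$ which does not dominate $B$ is orthogonal to $\eta$, hence proportional to $\eta$. By Zariski's lemma, \emph{the preimage of an irreducible curve $Z\subset B$ is irreducible}. We write $f^*Z=m_ZD$ with $D$ prime.

Let $Z_i$ be the curves with $m_i:=m_{Z_i}>1$. The pair $(B,\sum(1-1/m_i)Z_i)$ is klt by \cite{Amb05}. As $B$ is a surface, it therefore defines an orbifold $\cB$. For a smooth chart $U$ of $\cB$, the normalization $X_U$ of $X\times_BU$ is quasi-\'etale over $X$. The Lagrangian fibration $f_U:X_U\to U$ satisfies, equivariantly,
\begin{equation}\label{Matsushita}
R^if_{U*}\cO_{X_U}\simeq\Omega^i_U .
\end{equation}
Indeed, outside a finite set this is Matsushita's theorem \cite{Mat05} (see \cite{Schn} for non-compact bases), and both sides are reflexive \cite{Kol86}.

\subsection{Local monodromy}

Let $V$ be the variation of Hodge structures with fiber $H^1(F,\Q)$. We identify it with $H_1(F,\Q)$ through the polarization, and we set $M_X:=H_1(F,\Z)\subset V$.

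For an irreducible curve $Z\subset B$, let $\gamma_Z$ be the local monodromy of $V$ around $Z$. Let $1-\alpha_Z$ be the log canonical threshold of $f^*Z$ over the generic point of $Z$. If $t$ is a local equation of $Z$, a local generator of $f_*\omega_{X/B}=\cO(-K_B)$ has Hodge norm $|t|^{-\alpha_Z}$ up to logarithmic factors (see \cite{Kol07}). We denote by $D_z$ the fiber of $D\to Z$ over a general point $z$.

\begin{lemma}\label{local}
\begin{itemize}
\item[(i)] For a small Zariski open subset $Z^\circ\subset Z$, restriction embeds $T$ in $H^1(Z^\circ,R^1(f_{|D})_*\Q)$. The weight one part of $H^1(D_z,\Q)$ is non-zero.
\item[(ii)] Over $\Q$ we have $\gamma_Z=\mathrm{id}\oplus\gamma'$, where $\gamma'\in\SL_2(\Q)$ has eigenvalues $\exp(\pm2\pi i\alpha_Z)$.
\item[(iii)] We have $\alpha_Z\geq1-1/m_Z$. If $\alpha_Z=1/2$, then $m_Z=2$.
\item[(iv)] Let $\gamma_Z\neq1$ be unipotent, and let $n$ be the number of components of $D_z$. Then $\gamma_Z-1$ is $n$ times a primitive endomorphism of $M_X$. A primitive vector of $M_X\cap(\gamma_Z-1)V$, called a \emph{vanishing cycle}, maps to zero in $H_1(D_z,\Z)$.
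\end{itemize}
\end{lemma}
\begin{proof}
Let $\widetilde D\to D$ be a resolution. The form $\sigma$ vanishes on $\widetilde D_z$. As $T$ is irreducible and pure of weight $2$, it maps to zero in $H^2(D_z,\Q)$. The Leray sequence gives the map in (i). Since $\dim D=3$, the form $\sigma$ is non-zero on $\widetilde D$. So the map stays injective after pulling back to $\widetilde D$, and $H^1(D_z,\Q)\to H^1(\widetilde D_z,\Q)$ is non-zero. This proves (i).

The space $H^1(D_z,\Q)$ embeds in the invariant part of the limit mixed Hodge structure, and the polarization is non-degenerate on its weight one part. Hence $\gamma_Z$ fixes a symplectic plane pointwise, and its semisimple part has the eigenvalue $1$ on the limit of $H^{1,0}$. The other eigenvalue is the one on the limit of $H^{2,0}$, which is read from the Hodge norm. This proves (ii).

The inequality in (iii) is clear. If $m_Z=1$, then by \cite{HO09} the reduced fiber $D_z$ is smooth or of type $\mathrm I_n$, II, III or IV. So $\alpha_Z\in\{0,\frac16,\frac14,\frac13\}$, which completes (iii). In the situation of (iv), $\alpha_Z=0$ and $D_z$ is a cycle of $n$ ruled surfaces over an elliptic curve. The statement is then the Picard--Lefschetz formula; see \cite[Lemma 2.3]{FWZ}, whose proof is local on the base.
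\end{proof}

\section{A fibration with factorial base}\label{base}
\subsection{The orbifold base}

Pull-back embeds $\Pic\cB$ in $\Lambda$, so $\Pic\cB=\Z H$ with $H$ ample. The quotient $\Pic\cB/\Cl B=\bigoplus\Z/m_i$ is cyclic, so the $m_i$ are pairwise coprime. With $m:=\prod m_i$, the class $H_B:=mH$ generates $\Cl B$. Since $Z_i/m_i$ has order $m_i$ in the quotient, we get
\begin{equation}\label{coprime}
Z_i\sim\nu_iH_B\quad\text{with}\quad\gcd(\nu_i,m_i)=1 .
\end{equation}
For $y\in B$, let $n(y)$ be the order of the character by which the local group $G_y$ of $\cB$ acts on $H$. For a prime power $p^a>1$, we consider the closed set
$$B[p^a]:=\{y\in B\ |\ p^a\text{ divides }n(y)\}.$$

\begin{lemma}\label{strata}
\begin{itemize}
\item[(i)] The set $B[p^a]$ is empty, a point, or one of the curves $Z_i$.
\item[(ii)] If no $B[p^a]$ is a point, then $B$ is factorial.
\item[(iii)] For $k\in\Z$ we have $w(kf^*H)=e(\{y\in B\ |\ n(y)\nmid k\})$.
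\end{itemize}
\end{lemma}
\begin{proof}
Let $\pi:\cB\to B$ be the natural map. We have $R^1\pi_*\Z=0$, and $R^2\pi_*\Z$ has stalks $\Hom(G_y,\C^*)$. The Leray sequence gives an exact sequence
$$\Pic\cB=H^2(\cB,\Z)\longrightarrow H^0(B,R^2\pi_*\Z)\longrightarrow H^3(B,\Z)=H_1(B_{\reg},\Z)=0 .$$
So the middle group is cyclic. The set $B[p^a]$ is the support of the $p$-primary part of the image of $p^{a-1}H$. If it were disconnected, the middle group would contain $(\Z/p)^2$. Moreover, the curves contained in $B[p^a]$ are the $Z_i$ with $p^a\mid m_i$, and there is at most one. This proves (i). Under the hypothesis of (ii), it follows that $n(y)\mid m$ for all $y$. Then $H_B$ is Cartier.

By (\ref{Matsushita}), $\chi(X,kf^*H)=\sum(-1)^i\chi(\cB,\Omega^i_{\cB}(kH))$. In Kawasaki's formula for the right hand side, each twisted sector contributes its Euler class multiplied by the character of $kH$. By the Gauss--Bonnet formula, a stratum of $B$ then contributes its Euler characteristic multiplied by the average of this character over $G_y$. The total is $e(\{y\ |\ n(y)\mid k\})$. As $e(B)=3$, Lemma \ref{RR} gives (iii).
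\end{proof}

\subsection{Choice of the isotropic class}

For a prime $p$, set $\Lambda_p:=\Lambda\otimes\Z_p$ and $\Lambda_{0,p}:=\Lambda_0\otimes\Z_p$. Their quotient is the $p$-primary part of $\Lambda/\Lambda_0$, so $w$ is defined on $\Lambda_p$. By weak approximation on the isotropic cone and Lemma \ref{RR}, it takes integer values on isotropic vectors.

\begin{lemma}\label{Fourier}
There is an isotropic vector $\lambda\in\Lambda_p$ satisfying one of the following conditions:
\begin{itemize}
\item[(a)] $\lambda\in\Lambda_{0,p}$ and $\lambda\notin p\Lambda_p$;
\item[(b)] $p\lambda\in\Lambda_{0,p}$ and $w(\lambda)\geq2$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume the contrary. An anisotropic form over $\Q_p$ has rank at most $4$. Since $b\geq15$, there is a totally isotropic subspace $I_{\Q}\subset\Lambda\otimes\Q_p$ of dimension $6$. Set
$$I:=\{\lambda\in I_{\Q}\cap\Lambda_p\ |\ p\lambda\in\Lambda_{0,p}\}.$$
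If $\lambda\in I\cap\Lambda_{0,p}$, the failure of (a) gives $\lambda/p\in\Lambda_p$, hence $\lambda/p\in I$. So $w>0$ on $I\smallsetminus pI$. By the failure of (b), $w$ equals $1$ on all non-zero elements of $I/pI$. Equivalently,
$$w=p^{-6}\sum_{\psi\neq1}(1-\psi),$$
where $\psi$ runs through the characters of $I/pI$.

Fix $\psi\neq1$ and compare with (\ref{defw}). We find that $p^{-6}$ is the sum of the positive numbers $1/(|G_x|\det(1-g))$ over the pairs $(x,g)$ such that $\lambda\mapsto\lambda_x(g)$ is $\psi$. Take a point $x$ which occurs. The corresponding elements $g$ form a coset of the kernel of $G_x\to\Hom(I,\mu_p)$. If the image has order $n$, this coset contributes at least $1/(16n)$. Equality requires the coset to be $\{-\mathrm{id}\}$, and then $n=2$.

As $G_x$ acts freely on a sphere, its Sylow subgroups are cyclic or generalized quaternion. Hence $n=p$ for odd $p$, and $n\leq4$ for $p=2$. In all cases the contribution is strictly larger than $p^{-6}$, a contradiction.
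\end{proof}

\begin{prop}\label{factorial}
There is a very general fibration whose base is factorial.
\end{prop}
\begin{proof}
Conditions (a) and (b) are open. By weak approximation at the primes dividing $[\Lambda:\Lambda_0]$, there is a primitive isotropic $\eta\in\Lambda$ such that for every $p$ some $\lambda\in\Z_p\eta$ satisfies (a) or (b). At the remaining primes, $\eta$ itself satisfies (a). We take a fibration of class $\eta$ and fix $p$. By Lemma \ref{strata} (iii), in $\Lambda_p$ we have
$$w(tf^*H)=e\big(B[p^{v_p(t)+1}]\big)\quad\text{for all }t\in\Z_p\smallsetminus\{0\}.$$
If $f^*H\in\Lambda_{0,p}$, all the sets $B[p^a]$ have Euler characteristic $0$. Otherwise $\lambda$ satisfies (b) and $\lambda=tf^*H$ for some $t\in\Z_p$. Put $a_0:=v_p(t)+1$. Then $e(B[p^{a_0}])\geq2$, so $B[p^a]$ is a curve for all $a\leq a_0$. For $a>a_0$ we have $e(B[p^a])=0$. In no case is $B[p^a]$ a point, and Lemma \ref{strata} (ii) applies.
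\end{proof}

\section{Bounding the discriminant with paramodular forms}\label{modular}

\begin{lemma}\label{big}
The period map of $f$ is generically finite, the very general fiber has Picard number $1$, and the monodromy group of $V$ is Zariski dense in $\Sp_4$.
\end{lemma}
\begin{proof}
If $f$ were isotrivial, Lemma \ref{local} (i) would embed $T$ in $H^1(C,\Q)\otimes H^1(F,\Q)$ for some curve $C$. By \cite{vGV}, $F$ would then share a simple factor with the Kuga--Satake variety of $T$. This is impossible, since the spin representations of $\mathfrak{so}(T)$ have dimension at least $64$. So the period map is generically finite by \cite{Bak}, and the very general fiber has Picard number at most $2$.

Suppose that it is $2$. The monodromy acts by a sign on the line of $\mathrm{NS}(F)$ orthogonal to the polarization. This character is non-trivial, because $H^2(X,\Q)\to H^2(F,\Q)$ has rank $1$. It can ramify along $Z$ only if $\gamma_Z$ has the eigenvalue $-1$ on $\wedge^2V$. By Lemma \ref{local}, this forces $\alpha_Z=1/2$ and $m_Z=2$. There is at most one such curve, and by (\ref{coprime}) its class is not divisible by $2$. As $B_{\reg}$ is simply connected, no such character exists.

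So the generic Mumford--Tate group is $\mathrm{GSp}_4$. The connected algebraic monodromy group is a non-trivial normal subgroup of $\Sp_4$ \cite{And92}, hence equals $\Sp_4$.
\end{proof}

\begin{thm}[{\cite[Theorem 8.2]{GPY}}]\label{GPY}
Let $2d=a_1^2+\dots+a_j^2$ with positive integers $a_i$ and $j\leq7$. The Gritsenko lift of the theta block $\eta(\tau)^{24-3j}\prod_i\vartheta(\tau,a_iz)$ is a non-zero cusp form of weight $12-j$ for the paramodular group of level $d$. It is a Borcherds product, so it vanishes only along Humbert surfaces.
\end{thm}

For $d=1,2,4$ we take $j=2,4,5$. Every positive even integer other than $2,4,8,10,16$ is a sum of six positive squares \cite[Chapter 6]{Gro85}, and $10$ and $16$ are sums of seven. So we have such a form of weight $k(d)$, where
$$k(1)=10,\qquad k(2)=8,\qquad k(4)=7,\qquad k(d)\in\{5,6\}\ \text{otherwise}.$$

\begin{prop}\label{slope}
Let $M\subset V$ be a monodromy invariant lattice of type $(1,d)$, and $k:=k(d)$. There is an effective divisor $\Theta_M\sim-kK_B$ such that for every irreducible curve $Z$:
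\begin{itemize}
\item[(i)] $\mult_Z\Theta_M\geq k\alpha_Z$;
\item[(ii)] $\mult_Z\Theta_M\geq n$ if $\gamma_Z\neq1$ is unipotent and $\gamma_Z-1$ is divisible by $n$ on $M$;
\item[(iii)] $\mult_Z\Theta_M\geq\rk(\gamma_Z-1)$.
\end{itemize}
\end{prop}
\begin{proof}
The paramodular group is $\Sp(M)$. So the form $\Phi$ of Theorem \ref{GPY} pulls back to a section of $\cO(-kK_B)$ over the locus of smooth fibers. This section is non-zero by Lemma \ref{big}. Its Hodge norm is bounded, since $\Phi$ is a cusp form. Hence it extends to $B$, and its divisor $\Theta_M$ satisfies (i).

In the situation of (ii), $\gamma_Z-1$ has rank $1$ and the periods approach a one-dimensional boundary component. The variable of the corresponding Fourier--Jacobi expansion vanishes to order at least $n$ along $Z$. The expansion has no constant term, which gives (ii).

For (iii), Lemma \ref{local} (ii) leaves three cases. If $\alpha_Z=0$, we use (ii). If $\alpha_Z\geq1/4$, then $k\alpha_Z>1$ and we use (i). If $\alpha_Z=1/6$, then $M$ is the orthogonal direct sum of $\ker(\gamma_Z-1)$ and $\ker(\gamma_Z^2-\gamma_Z+1)$. Thus $\Sp(M)$ contains $\SL_2(\Z)^2$, and the limit period lies on the corresponding product locus $\tau_{12}=0$. Let $s$ be the vanishing order of $\Phi$ along this locus. The leading Taylor coefficient is a non-zero cusp form of weight $k+s$ for $\SL_2(\Z)^2$, so $k+s\geq12$. As $\tau_{12}=O(|t|^{1/6})$, we get $\mult_Z\Theta_M\geq(k+s)/6\geq2$.
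\end{proof}

\begin{prop}\label{plane}
If $B$ is factorial, then $B\simeq\bP^2$.
\end{prop}
\begin{proof}
The groups $H^2(B,\Z)=\Pic B$ and $H_2(B,\Z)=\Cl B$ are dual, so $H_B^2=1$. Then $-K_B$ is an odd multiple of $H_B$ by Riemann--Roch. So $B$ is $\bP^2$ or a Gorenstein del Pezzo surface of degree $1$.

In the second case, a general member $C$ of the pencil $|-K_B|$ is a smooth elliptic curve in $B_{\reg}$. By Lemma \ref{big}, $V$ has no constant part on $C$. Hence $\dim H^1(C,V)$ is the sum of the ranks of $\gamma-1$ over the local monodromies $\gamma$ on $C$. Let $\Theta:=\Theta_{M_X}$, so that $\Theta\cdot C\leq10$. Away from the base point of the pencil, each rank is at most the local intersection number of $\Theta$ and $C$. The same holds at the base point if the intersection number there is at most $1$. Otherwise the rank, being at most $4$, exceeds it by at most $2$. So $\dim H^1(C,V)\leq12$. But $H^1(C,V)$ contains $T$ by Lemma \ref{local} (i).
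\end{proof}

\section{In search of a K3 surface over the dual plane}\label{radon}

From now on, $f:X\to P$ is any very general fibration with base $P=\bP^2$. We denote by $P^\vee$ the dual plane and by $\Fl\subset P\times P^\vee$ the incidence variety. A point $y\in P$ corresponds to a line $y^\vee\subset P^\vee$. For a general line $\ell\subset P$, the threefold $X_\ell:=f^{-1}(\ell)$ is smooth. We set
$$\kappa:=\sum_Z\deg Z\cdot\rk(\gamma_Z-1),\qquad\text{so that}\qquad\dim H^1(\ell,V)=\kappa-8 .$$

\subsection{The Radon transform}

Taking invariants in (\ref{Matsushita}) gives $R^if_*\cO_X=\Omega^i_P$. Since $\Omega^1_{P|\ell}=\cO(-1)\oplus\cO(-2)$, we get $h^{2,0}(X_\ell)=1$. Hence there is an orthogonal decomposition
$$H^1(\ell,V)=T\oplus W$$
with $W$ of type $(1,1)$. As $\ell$ varies, $W$ is a local system on an open subset of $P^\vee$. It preserves a lattice and a definite form, so its monodromy group $G$ is finite. Let $r$ be its rank.

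\begin{prop}\label{inversion}
We have $r\geq1$, and $W$ is absolutely irreducible and non-trivial. If $W$ is given the Hodge type $(0,0)$, then $V$ is isomorphic to the variation $y\mapsto H^1(y^\vee,W)$, and $T$ is a Hodge substructure of $\IH^2(P^\vee,W)$.
\end{prop}
\begin{proof}
By the decomposition theorem, $H^2(X,\Q)$ contains $H^2(P,\Q)\oplus\IH^1(P,V)\oplus\IH^0(P,\wedge^2V)$. So $\dim\IH^1(P,V)\leq b-2$. This group surjects onto the monodromy invariants of $H^1(\ell,V)$, which contain $T$. Therefore both spaces are equal to $T$, and $W$ has no invariants.

The Radon transform is an equivalence between perverse sheaves modulo constant sheaves on $P$ and on $P^\vee$, whose inverse is again the Radon transform \cite{Bry86}. By Lemma \ref{big} and the decomposition theorem, the transform of the intersection complex of $V$ is thus the sum of constant sheaves and one absolutely simple perverse sheaf $\mathcal W$. The generic stalk of $\mathcal W$ is $W$.

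Suppose $W=0$. The transform of a skyscraper sheaf is supported on a line, so $\mathcal W$ comes from a local system $E$ on a curve $\Gamma\subset P^\vee$. Then $V$ is a summand of $y\mapsto\bigoplus_{x\in\Gamma\cap y^\vee}E_x$. On the preimage of $\Gamma$ in $\Fl$ we obtain a non-zero map from $V$ to $E$. It is injective, since $V$ stays irreducible on finite covers. So $V$ is constant on the lines parametrized by $\Gamma$, contradicting the generic finiteness of the period map.

Hence $r\geq1$, and $H^1(y^\vee,W)$ is the sum of $V$ and a constant part, which comes from $\IH^1(P^\vee,W)$. The latter is a summand of $\IH^2(\Fl,V)=\IH^2(P,V)$, hence of $H^3(X,\Q)$. It vanishes by Lemma \ref{b3}. The resulting isomorphism with $V$ respects Hodge structures, as $V$ is absolutely irreducible. Finally, $T=\IH^1(P,V)$ is a summand of $\IH^2(\Fl,W)=\IH^2(P^\vee,W)$.
\end{proof}

We have $\kappa=b+6+r\geq22$. For an invariant lattice $M$ of type $(1,d)$, Proposition \ref{slope} gives
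\begin{equation}\label{slack}
\sum_Z\deg Z\cdot\big(\mult_Z\Theta_M-\rk(\gamma_Z-1)\big)=3k(d)-\kappa\leq3k(d)-22,
\end{equation}
and all terms of the sum are non-negative. We obtain:

\begin{cor}\label{types}
Every invariant lattice in $V$ has type $(1,1)$ or $(1,2)$. If $r\geq4$, only the type $(1,1)$ occurs.
\end{cor}

\subsection{Multiple fibers}

\begin{prop}\label{nomultiple}
We have $m_Z=1$ for every curve $Z\subset P$.
\end{prop}
\begin{proof}
Suppose $m_Z>1$. We first show that $Z$ is a line, using (\ref{slack}) and $\mult_Z\Theta_M\geq k(1-1/m_Z)$. For $k=8$ we get $2\deg Z\leq2$. For $k=10$ and $m_Z\geq3$ we get $5\deg Z\leq8$. For $k=10$ and $m_Z=2$ we get $3\deg Z\leq8$, and $\deg Z$ is odd by (\ref{coprime}).

The surface $D_z$ is the quotient of a reduced fiber of $f_U$ by a free action of $\mu_{m_Z}$, which acts on the chart $U$ as a reflection group. By (\ref{Matsushita}) and base change, $H^2(D_z,\cO)=0$, and $H^1(D_z,\cO)$ is spanned by the image of $du$, where $u$ is a local coordinate along $Z$. So $\omega_{D_z}$ is a non-trivial torsion line bundle. By Lemma \ref{local} (i), the one-dimensional group $\Pic^0(D_z)$ is an elliptic curve.

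Let $\pi:\Sigma\to Z$ be the relatively minimal genus one fibration whose general fiber is the Albanese torsor of $D_z$, and let $a:D\dashrightarrow\Sigma$ be the Albanese map. By Lemma \ref{local} (i), $T\subset H^2(\Sigma,\Q)$ and $\sigma_{|D}$ is a pull-back from $\Sigma$. The Hamiltonian vector field of $u$ is tangent to $D_z$. It is not killed by $a$, because $du$ is non-zero on $D$. Its flow therefore makes $D_z\to\Sigma_z$ a locally trivial fibration. The fiber is reduced, and it is connected since $a^*$ is injective on $\Pic^0$. A reduced connected curve with torsion dualizing sheaf has arithmetic genus $1$, so this sheaf has a section and is trivial. Hence $\omega_{D_z}$ is the pull-back of a unique non-trivial torsion line bundle on $\Sigma_z$. In other words, the Jacobian fibration $J$ of $\Sigma$ has a non-zero torsion section.

Let $\widetilde D$ be a resolution of $D$ mapping to $\Sigma$. The line bundle $R^1\pi_*\cO_\Sigma$ has degree $-\chi(\cO_\Sigma)$ and is a direct summand of the first direct image of $\cO_{\widetilde D}$ \cite{Kol86}. Restriction from $X$ gives a map
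$$\cO(-1)\oplus\cO(-2)=\Omega^1_{P|Z}\longrightarrow R^1\pi_*\cO_\Sigma,$$
which is non-zero on $du$. So $\chi(\cO_J)=\chi(\cO_\Sigma)\leq2$. As $T\subset H^2(J,\Q)$, the surface $J$ is a K3 surface. Translation by the torsion section is a symplectic automorphism, whose coinvariant lattice has rank at least $8$ \cite{Nik79}. This lattice is orthogonal to the fiber class and to an invariant ample class. So $J$ has Picard number at least $10$, contradicting $\dim T\geq13$.
\end{proof}

\subsection{Bounding the rank}

\begin{prop}\label{rank}
We have $r\leq3$.
\end{prop}
\begin{proof}
Suppose $r\geq4$, so that $\dim H^1(\ell,V)\geq17$. By Corollary \ref{types}, $M_X$ has type $(1,1)$. Moreover, $M_X/pM_X$ has no invariant line for any prime $p$, since such a line would give a lattice of type $(1,p)$.

By the Torelli theorem, only countably many projective K3 surfaces have rational transcendental Hodge structure $T$. Let $k_0\subset\C$ be a countable algebraically closed field over which all of them, as well as $f$, are defined. We take $\ell$ generic over $k_0$. Let $Y\to\ell$ be the relatively minimal genus $2$ fibration whose Jacobians are the Albanese varieties of the fibers of $f$. Since the period map is generically finite,
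\begin{equation}\label{field}
\text{$Y$ and its pencil cannot be defined over a field of transcendence degree $\leq1$ over $k_0$.}
\end{equation}

The surface $Y$ has irregularity $0$, $p_g=1$ and transcendental Hodge structure $T$. By Horikawa \cite{Hor77}, $K_Y^2=2\chi(\cO_Y)-6+s=s-2$. Here $s$ is a sum of non-negative indices attached to the fibers, and in his classification a fiber of index $i$ has at least $i+1$ components. Noether's formula gives $b_2(Y)=24-s$, hence $\dim H^1(\ell,V)\leq22-2s$. Therefore $s\leq2$ and $K_Y^2\leq0$.

Let $Y_0$ be the minimal model of $Y$, with canonical class $K_0$. Let $C$ be a general member of the induced pencil, and $\mu_i\geq1$ the multiplicities of its base points. Then
$$K_0\cdot C=2-\sum\mu_i\qquad\text{and}\qquad C^2=\sum\mu_i^2 .$$

\emph{Case 1: $Y_0$ is of general type.} There is exactly one base point, and $K_0^2=K_0\cdot C=C^2=1$. By the Hodge index theorem, $C-K_0$ is torsion. It is non-zero, since $h^0(C)>p_g$. As $Y\to\ell$ has a section, this class restricts non-trivially to the general fiber. This gives an invariant line modulo some prime, which is impossible.

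\emph{Case 2: $Y_0$ is properly elliptic.} We have $K_0\equiv\sum(1-1/n_i)E$, where $E$ is the fiber class and the $n_i$ are the multiplicities. Moreover $E\cdot C\geq2$. If there are at least two multiple fibers, then both are double and $E\cdot C=2$. They cut out two Weierstrass points on $C$, which give an invariant line modulo $2$.

So there is a single multiple fiber, over a point $x$. The Jacobian fibration of $Y_0$ is a K3 surface defined over $k_0$. By Ogg--Shafarevich theory, $Y_0$ is defined over the algebraic closure of $k_0(x)$. So is the pencil, which is a complete linear system because $C^2\leq1$. This contradicts (\ref{field}).

\emph{Case 3: $Y_0$ is a K3 surface.} It is defined over $k_0$, and $\sum\mu_i=2$. Suppose that there is a double base point. It determines the pencil inside $|C|$, so it is generic by (\ref{field}). But $|C|$ maps $Y_0$ onto a surface in $\bP^3$, so only one member is singular at a generic point.

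Hence $C^2=2$, and by (\ref{field}) the pencil is a generic line $\ell'$ of the plane $P':=|C|$. The period maps of $P$ and $P'$ to $\mathcal A_2$ are then both generically finite, and $\ell\simeq\ell'$ over $\mathcal A_2$. Spread this isomorphism out over $k_0$. The graphs sweep out a two-dimensional component of $P\times_{\mathcal A_2}P'$. Locally this component is the graph of a biholomorphism which takes an open set of lines to lines. Such a map is projective, so the component is the graph of an isomorphism $P\simeq P'$. Under it, $V$ and the local system of the curves of $|C|$ agree on $\ell$, hence everywhere by the Lefschetz theorem. The second one is the Radon transform of the rank one local system attached to the double plane $Y_0$. So $r=1$, a contradiction.
\end{proof}

\subsection{The two remaining cases}

For a representation $\rho$ of $G$, set $h(\rho):=\dim H^1(y^\vee,\rho)$ with $y$ general. If $\rho$ has no invariants, then $h(\rho)=\sum\rk(\rho(g)-1)-2\dim\rho$, where $g$ runs through the local monodromies on $y^\vee$. By Proposition \ref{inversion}, $h(W)=4$.

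A subgroup $G'\subset G$ defines a finite normal cover $S\to P^\vee$. If $G'$ fixes a non-zero vector of $W$, then $T\subset\IH^2(S,\Q)$.

\begin{lemma}\label{cover}
Let $S\to P^\vee$ be a finite normal cover of degree $n$ with $T\subset\IH^2(S,\Q)$. Let $C$ be the preimage of a general line.
\begin{itemize}
\item[(i)] We have $2g(C)-2\geq n$. If equality holds, $S$ is a K3 surface with Du Val singularities.
\item[(ii)] If $n=6$ and $g(C)=4$, no involution of $S$ over $P^\vee$ acts by $-1$ on $T$ and has exactly two fixed points on $C$.
\end{itemize}
\end{lemma}
\begin{proof}
A resolution of $S$ has a non-zero $2$-form, so $2g(C)-2-n=K_S\cdot C\geq0$. In case of equality, this form has no zero on $S_{\reg}$. Then $S$ has canonical singularities and trivial canonical class. As $\dim T>6$, it is a K3 surface.

An involution as in (ii) is anti-symplectic on the minimal resolution, and its fixed curve has degree $2$ on $C$. By the Hodge index theorem, each component has square at most $4/6$, hence genus at most $1$. By \cite{Nik81}, the invariant lattice then has rank at least $10$. This contradicts $\dim T\geq13$.
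\end{proof}

\begin{prop}\label{cases}
One of the following holds.
\begin{itemize}
\item[(A)] $r=1$, and $W$ defines a K3 double plane $S$ branched along a sextic with simple singularities, of total Milnor number at most $8$. We have $V=H^1(C,\Q)$, where $C\subset S$ is the preimage of $y^\vee$.
\item[(B)] $r=2$ and $G$ is dihedral of order $8$. Its two classes of reflections define K3 surfaces $S_1,S_2$ of degree $4$ over $P^\vee$, with Du Val singularities. Each $S_i$ is a double cover of a double plane branched along a quartic $B_i$. The quartics are distinct, and each is smooth or has a single node. Over $y^\vee$ we get double covers $C_i\to E_i$ of an elliptic curve by a curve of genus $3$, and $V=H^1(C_i,\Q)^-$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Rank 1.} There are six branch points on $y^\vee$, and Lemma \ref{cover} (i) applies. If $\mu$ is the total Milnor number, then $13\leq\dim T\leq21-\mu$.

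\emph{Rank 3.} An irreducible finite subgroup of $\GL_3(\Q)$ is conjugate to a group of signed permutation matrices. So $V$ is the anti-invariant part of a double cover $C\to\overline C$, where $\overline C$ has degree $3$ over $y^\vee$. Then $g(C)=g(\overline C)+2$, and there are $6-2g(\overline C)$ ramification points. By Lemma \ref{cover} (i), $g(\overline C)\in\{2,3\}$, and Lemma \ref{cover} (ii) excludes the value $2$. So $C\to\overline C$ is unramified, and every local monodromy has an even number of signs. Hence $G\subset W(D_3)=\mathfrak S_4$ and $W$ is the standard representation. The associated cover of degree $4$ has genus $2$, contradicting Lemma \ref{cover} (i).

\emph{Rank 2.} The group $G$ is dihedral of order $6$, $8$ or $12$, and $\sum\rk(g-1)=8$ on $W$. For order $6$ we get a triple cover of genus $2$, which is impossible. Otherwise let $s_1,s_2$ represent the two classes of reflections. Let $\varepsilon_i$ be the non-trivial character with $\varepsilon_i(s_i)=1$, and $n_i$ its number of branch points on $y^\vee$. A reflection is non-trivial for exactly one $\varepsilon_i$. So the $n_i$ are positive even integers with $n_1+n_2\leq8$.

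Suppose $|G|=12$. The permutation representation on $G/\langle s_i\rangle$ is $1\oplus\varepsilon_i\oplus W\oplus W'$ with $W':=W\otimes\varepsilon_i$. We have $h(W')\leq4$, and $-1\in G$ acts trivially exactly on $1\oplus W'$. If $n_i=2$, the corresponding curve has degree $6$ and genus $2+h(W')/2$. Lemma \ref{cover} (i) forces $h(W')=4$. Then $-1$ has two fixed points, contradicting Lemma \ref{cover} (ii).

So $n_1=n_2=4$, and no local monodromy has order $3$. The group $G$ preserves a root lattice $A_2\subset W$, whose reduction modulo $3$ has composition factors $\varepsilon_1$ and $\varepsilon_2$. A non-trivial local monodromy $g$ has order $2$, or else $g-1$ is invertible over $\Z$. Hence over $\Z_3$ taking local invariants is exact, and Poincar\'e duality makes $H^1(y^\vee,A_2)$ and $H^1(y^\vee,A_2^\vee)$ dual lattices. Their quotient is $H^1(y^\vee,\varepsilon_i\otimes\mathbb F_3)\simeq\mathbb F_3^2$ for one of the indices $i$. So $V$ has an invariant lattice of type $(1,d)$ with $3\mid d$, contradicting Corollary \ref{types}.

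Thus $|G|=8$, and the permutation representation on $G/\langle s_i\rangle$ is $1\oplus\varepsilon_i\oplus W$. The corresponding curve has genus $1+n_i/2$. By Lemma \ref{cover} (i), $n_1=n_2=4$ and both covers are K3 surfaces.

It remains to describe the quartics. The square of the $2$-form of $S_i$ descends to the double plane, so the branch curve of $S_i$ lies in $|-2K|\simeq\bP^6$. It determines $S_i$ up to finitely many choices. The group $\mathrm{PGL}_3$ acts on these data with finite stabilizers, since a polarized K3 surface has finitely many automorphisms. Quartics with more than a single node have codimension $2$ in $\bP^{14}$, so they give at most $12+6-8=10$ moduli. If $B_1=B_2$, the branch curve is the preimage of $B_i$, which gives $6$ moduli. Both situations are excluded, because $T$ is very general in a domain of dimension at least $11$.
\end{proof}

\section{Monodromy invariant lattices}\label{lattices}

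In both cases of Proposition \ref{cases}, we equip $V$ with the intersection form $\langle\, ,\rangle$ of the curves ($C$ or $C_1$). Dual lattices are taken for this form.

\begin{lemma}\label{sandwich}
Let $Z$ be an irreducible curve of degree at least $9$ with $\gamma_Z(x)=x\pm\langle x,a\rangle a$, where $a\in V$ is a non-zero integral cycle. Let $M$ be the span of the monodromy orbit of $a$. Then $[M^\vee:M]$ is $1$ or $4$. Every invariant lattice, rescaled so that $a$ is primitive in it, lies between $M$ and $M^\vee$.
\end{lemma}
\begin{proof}
As $V$ is irreducible, $M$ is a lattice. If the form is divisible by $n$ on $M$, so is $\gamma_Z-1$. By Proposition \ref{slope} (ii) and (\ref{slack}), $9(n-1)\leq8$. So the form is primitive on $M$, and Corollary \ref{types} gives the index. An invariant lattice in which $a$ is primitive contains $M$. Being stable under $\gamma_Z$ and its conjugates, it pairs integrally with the orbit of $a$.
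\end{proof}

Let $\mathcal T$ be the group of monodromy invariants of $V/M_X$. It is the group of torsion sections of the Albanese fibration of $f$, over $P$ or over a general line.

\begin{prop}\label{MX}
The lattice $M_X$ is spanned by its vanishing cycles. Up to rescaling, one of the following holds.
\begin{itemize}
\item[(A1)] We are in case (A), $M_X=H_1(C,\Z)$ and $\mathcal T=0$.
\item[(A2)] We are in case (A), $|\mathcal T|\leq2$, and $\gamma_Z-1$ is divisible by $2$ on $M_X$ for some unipotent $\gamma_Z\neq1$.
\item[(B)] $M_X=H_1(J(C_i)/J(E_i),\Z)$ for $i=1$ or $2$, and $\mathcal T=0$.
\end{itemize}
\end{prop}
\begin{proof}
In each case we apply Lemma \ref{sandwich} and rescale $M_X$ accordingly. An element of $\mathcal T$ then pairs integrally with the orbit of $a$, so $\mathcal T\subset M^\vee/M_X$.

\emph{Case (A).} The total Milnor number is at most $8$. So the sextic is irreducible, or a line and an irreducible quintic, or a smooth conic and a smooth quartic meeting transversally. By the Pl\"ucker formula, the dual $Z$ of its largest component has degree at least $12$. Its local monodromy is a Dehn twist. Put $J:=H_1(C,\Z)$, so that $M\subset J\subset M^\vee$.

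The group $J/2J$ consists of the even subsets of the six branch points, modulo complement. The monodromy acts as the full symmetric group on the points of an irreducible plane curve. So the image of $M$ is spanned by the pairs of points on the largest component. For a quintic or a sextic this is all of $J/2J$. As $[J:M]\leq2$, we get $M=J=M^\vee$, which is (A1).

For a conic and a quartic, $[J:M]=2$. The dual conic has monodromy $x\mapsto x\pm\langle x,u\rangle u$, and
$$M=\{x\in J\ |\ \langle x,u\rangle\in2\Z\},\qquad M^\vee=J+\Z\,\tfrac u2 .$$
The line dual to a node has monodromy $x\mapsto x\pm2\langle x,v\rangle v$, with $\langle u,v\rangle$ odd. It acts non-trivially on $M^\vee/M$. Hence $|\mathcal T|\leq2$, and $M_X$ is $M$, $J=M+\Z v$ or $M^\vee$. Each of these is spanned by its vanishing cycles. The operator $\gamma-1$ is divisible by $2$ on $J$ for the line, and on $M$ and $M^\vee$ for the conic. This is (A2).

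\emph{Case (B).} Put $M_i:=H_1(C_i,\Z)^-$. Its dual is $H_1(J(C_i)/J(E_i),\Z)$, and its discriminant group is $J(E_i)[2]$. Since $B_i$ is irreducible, the monodromy acts on this group through all of $\GL_2(\mathbb F_2)$.

The dual curve of $B_2$ has degree at least $10$. Along it, two branch points of $C_1\to E_1$ collide while $E_1$ stays smooth. So the monodromy is a Dehn twist in a non-zero cycle $a\in M_1$. From $M\subset M_1\subset M_1^\vee\subset M^\vee$ we get $M=M_1$. Thus $M_1$ and $M_1^\vee$ are the only invariant lattices up to rescaling, and $\mathcal T=0$. By symmetry, $M_2$ is also spanned by vanishing cycles.

The local system $J(E_2)[2]$ ramifies along the dual of $B_2$, whereas $J(E_1)[2]$ does not. So $M_2$ is not a multiple of $M_1$. Hence $M_2\simeq M_1^\vee$ and $M_1\simeq M_2^\vee$, which gives (B).
\end{proof}

\section{Determining the deformation class}\label{end}

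It remains to control the torsor $X$ under its Albanese fibration. We call $\int_Fc$ the \emph{degree} of a class $c\in H^4(X_\ell,\Z)$.

\begin{lemma}\label{degreeone}
There is a class of degree $1$ in $H^4(X_\ell,\Z)$.
\end{lemma}
\begin{proof}
Let $p$ be a prime. The fibers over $\ell$ are reduced by Proposition \ref{nomultiple}. So a section of $R^1f_*\mathbb F_p$ over $\ell$ is determined by a homomorphism $M_X\to\mathbb F_p$. This homomorphism kills the vanishing cycles by Lemma \ref{local} (iv), so it is zero by Proposition \ref{MX}. The Leray sequence now shows that $H^1(X_\ell,\mathbb F_p)=0$ and that $[F]$ is non-zero in $H^2(X_\ell,\mathbb F_p)$. Hence $H^2(X_\ell,\Z)$ is torsion-free and $[F]$ is primitive. We conclude by Poincar\'e duality.
\end{proof}

Let $h$ be an ample class on $X$, and let $N$ be the quotient of $H^4(X_\ell,\Q)$ by the classes supported on fibers. By the Leray sequence and cup product with $h$,
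$$N\simeq\Q h^2\oplus T\oplus W,$$
compatibly with the monodromy over $P^\vee$.

\begin{lemma}\label{normal}
An integral Hodge class $c$ of degree $1$ determines a section $s_c$ of $X_\ell\to\ell$. If $c$ and $c'$ have the same image in $N$, then $s_c$ and $s_{c'}$ differ by an element of $\mathcal T$.
\end{lemma}
\begin{proof}
Lift $c$ to the Deligne cohomology group $H^4_{\mathcal D}(X_\ell,\Z(2))$ and restrict it to the smooth fibers. The degree $1$ part of $H^4_{\mathcal D}(F,\Z(2))$ is the Albanese torsor of $F$, that is, $F$ itself. We obtain a holomorphic section. It is independent of the lift, as $V$ has no constant part on $\ell$. A multiple of $c$ is algebraic by the Lefschetz theorems, so the section lies in an algebraic multisection and is algebraic. Under the last hypothesis, the normal function $s_c-s_{c'}$ has torsion cohomology class. Since there is no constant part, it is torsion.
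\end{proof}

\begin{prop}\label{section}
There is a very general fibration over $\bP^2$ which has a rational section.
\end{prop}
\begin{proof}
Put $\eta:=c_1(f^*\cO(1))$. Since $R^if_*\cO_X=\Omega^i_P$, the bundle $f^*\cO(1)$ has no higher cohomology. So $f$ extends to all small deformations on which $\eta$ stays of type $(1,1)$. Very general fibrations are dense among these. We may therefore assume that $X$ is outside the proper analytic subset where the local systems $H^4(X_\ell,\Z)\to N$ over $P^\vee$ change. All deformations below are small enough to preserve them.

\emph{Step 1: making a class Hodge.} Let $c$ be an integral class of degree $1$. As $h^{2,0}(X_\ell)=1$, it is a Hodge class exactly when $\int_{X_\ell}\sigma c=0$. Adding $ht$ with $t\in T\cap\Lambda_0$ changes neither the degree nor the $W$-component of $c$. It changes the integral by a fixed non-zero multiple of $q(\sigma,t)$. These numbers are dense in $\C$, because the period is very general. So we can make $\epsilon:=\int\sigma c$ arbitrarily small.

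On the deformation with period $\sigma-\epsilon\eta$, the class $c$ is Hodge. Its Hodge locus is the orthogonal complement of a rational class which pairs non-trivially with $\eta$. A very general nearby point of this locus is thus a very general fibration on which $c$ is Hodge. The same then holds for all parallel transports of $c$ over $P^\vee$.

\emph{Step 2: a class of degree $1$ with zero $W$-component.} By Lemma \ref{degreeone}, the $W$-components of the integral classes of degree $1$ form a $G$-stable coset of a $G$-stable lattice. In case (B) this lattice is the square lattice $\Z[i]$, so the coset contains $0$ or $(1+i)/2$. The latter is fixed by a reflection. Hence, in both cases, either we are done or we can choose $c$ whose $W$-component has an orbit defining one of the K3 surfaces $S$, $S_1$, $S_2$. By Step 1, we may assume that $c$ is Hodge.

As $\ell$ varies, the sections $s_c$ are parametrized birationally by an irreducible finite normal cover $S'\to P^\vee$. By Lemma \ref{normal}, it has degree at most $|\mathcal T|$ over the K3 surface. This degree can be $2$ only in case (A2). Then the double cover of the curve over $y^\vee$ is induced by the \'etale cover $F\to F/\mathcal T$, so it has genus $3$. By Lemma \ref{cover} (i), in all cases $S'$ is a K3 surface of degree $2$ or $4$ over $P^\vee$.

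On its minimal resolution $\widetilde S'$, the pull-back $L$ of $\cO(1)$ has square $2$ or $4$. So $L$ is primitive in the even unimodular lattice $H^2(\widetilde S',\Z)$, and there is a class $\beta$ with $\beta\cdot L=1$. Evaluating the sections gives a rational map over $P$,
$$\Fl\times_{P^\vee}\widetilde S'\dashrightarrow X .$$
Pull $\beta$ back to a resolution of this map and push it forward. We obtain a class in $H^4(X_{\reg},\Z)$ of degree $\beta\cdot L=1$. Its restriction to $X_\ell$ is monodromy invariant, so its $W$-component is zero.

\emph{Step 3: the section.} Apply Step 1 to this new class $c$. Modulo $\mathcal T$, the section $s_c$ now depends only on $\ell$. This gives a rational map $\Fl\dashrightarrow X/\mathcal T$ over $P$. The fibers of $\Fl\to P$ are rational curves and they map to abelian surfaces. So the map descends to a rational section of $X/\mathcal T$. Its preimage in $X$ is a multisection which contains a section over a general line. By Bertini's theorem, each of its components stays irreducible over a general line. Hence one component has degree $1$.
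\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We take $f$ as in Proposition \ref{section}. Then $X$ is birational to the family of abelian surfaces given by $(V,M_X)$. Birational irreducible symplectic orbifolds are deformation equivalent \cite[Theorem 1.1]{MR20}. We go through the cases of Proposition \ref{MX}.

\emph{Case (A1).} Let $\widetilde S$ be the minimal resolution of $S$. A general pair of points $\xi$ of $\widetilde S$ lies on a unique curve $C$ of the net. The map $\xi\mapsto\xi-K_C$ is birational from $\widetilde S^{[2]}$ to $X$. So $X$ is of $K3^{[2]}$-type.

\emph{Case (A2).} Let $Z$ be the curve given by Proposition \ref{MX}. The rational section meets exactly one component of $D_z$. Since $D$ is irreducible, the components of $D_z$ are permuted transitively as $z$ varies. So $D_z$ is irreducible, and $\gamma_Z-1$ is primitive by Lemma \ref{local} (iv). Hence this case does not occur.

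\emph{Case (B).} Let $\widetilde S$ be the minimal resolution of $S_i$. The torsor $\Pic^2(C_i)/J(E_i)$ has a canonical point, the image of $\Pic^1(E_i)$. So it is identified with $J(C_i)/J(E_i)$. The theta divisor has degree $2$ on $J(E_i)$, so $C_i^{(2)}$ maps onto this surface with degree $2$. As in the first case, we obtain a rational map
$$\widetilde S^{[2]}\dashrightarrow X,$$
now of degree $2$. Its covering involution $\iota$ is birational and symplectic.

The anti-invariant lattice $R\subset H^2(\widetilde S^{[2]},\Z)$ is non-zero, since birational automorphisms act faithfully. It is orthogonal to $T$ and to an invariant class in the interior of the movable cone. So $R$ is negative definite of rank at most $9$, and it contains no class of square $-2$ \cite{Mar11}. Extend $\iota^*$ to the Mukai lattice by the identity on the orthogonal complement. By \cite[Section 2]{Huy16}, $R(-1)$ is then the anti-invariant lattice of an involution of the Leech lattice. These lattices have rank $8$, $12$, $16$ or $24$, and the one of rank $8$ is $E_8(2)$. Hence $R\simeq E_8(-2)$.

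The primitive wall divisors of $K3^{[2]}$-type have square $-2$ or $-10$, so $R$ contains none. A general invariant class of the movable cone is therefore ample on some birational model $Y$ of $\widetilde S^{[2]}$, and $\iota$ is regular on $Y$. Thus $X$ is birational to $Y/\iota$, and so to a Nikulin orbifold.
\end{proof}

\section{Application}\label{application}

The results known for the Nikulin deformation class now hold under a hypothesis on $b_2$ alone.

\begin{cor}\label{walls}
Let $X$ be a singular irreducible symplectic orbifold of dimension $4$ with $b_2(X)\geq15$. Then $X$ has exactly $28$ singular points, all of type $\C^4/\{\pm1\}$. Its Fujiki constant is $6$, and
$$H^2(X,\Z)\simeq U(2)^3\oplus E_8(-1)\oplus(-2)^2 .$$
A primitive class $D\in\Pic X$ is a wall divisor exactly in the following cases:
\begin{itemize}
\item[(i)] its square and divisibility are $(-2,1)$, $(-4,2)$ or $(-6,2)$;
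\item[(ii)] they are $(-12,2)$, and the component of $D$ in $U(2)^3$ is divisible by $2$.
\end{itemize}
\end{cor}
\begin{proof}
By Theorem \ref{main}, $X$ is of Nikulin-type. Deformations are locally trivial \cite{Men20}, so $X$ has the singularities of a Nikulin orbifold. The lattice and the Fujiki constant are given by \cite{Men15}, and the wall divisors by \cite[Theorem 1.2]{MR22}.
\end{proof}

\end{document}
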